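\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\Ob}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\Lc}{\mathcal L}
\newcommand{\bU}{\mathbf U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

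\title{On uniform quantitative unique continuation for waves in periodic media and applications to control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the wave equation in a locally periodic medium of period $\ve$, with coefficients that are only bounded and measurable in the fast variable. We prove a logarithmic stability estimate for unique continuation from an arbitrary open set, with constants independent of $\ve$ and an additive error of order $\ve$. The estimate holds above the critical time of the homogenized metric and fails below it. The logarithmic modulus and the error term are optimal as well. As applications we obtain uniform bounds for the cost of approximate controls and for the decay of damped waves, with no geometric control condition. The proof combines a Carleman estimate, valid for parameters up to $c/\ve$, with band limited cut-offs in time.
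\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Suppose that a wave in a bounded domain $\Omega$ is small on a cylinder $(-T,T)\times\omega$, where $\omega\subset\Omega$ is open. How small is it in the whole of $\Omega$? By duality, an answer to this question bounds the cost of controlling waves from $\omega$. This paper treats the question for a composite medium whose microstructure has a small period $\ve$. The aim is an answer which is \emph{uniform in $\ve$}.

For a fixed smooth medium the situation is well understood. A Lipschitz estimate is essentially equivalent to the geometric control condition of Bardos, Lebeau and Rauch~\cite{BLR92}. For an arbitrary $\omega$, uniqueness in large time is due to Robbiano~\cite{Rob91}. Tataru~\cite{Tat95} proved it as soon as $T$ exceeds the largest travel time from a point of $\Omega$ to $\omega$, which is optimal; see also~\cite{Hor97,RZ98} and, for Lipschitz metrics,~\cite{HL26}. Stability estimates were given in~\cite{Rob95,BKL16}. Laurent and L\'eautaud~\cite{LL19} then proved that in the optimal time the initial data $(u_0,u_1)$ of a wave $u$ satisfy
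\begin{equation}\label{LL}
\|(u_0,u_1)\|_{L^2\times H^{-1}}\le e^{C\mu}\|u\|_{L^2((-T,T)\times\omega)}+\frac C\mu\|(u_0,u_1)\|_{H^1_0\times L^2},\qquad\mu\ge1.
\end{equation}
The dependence on $\mu$ cannot be improved in general~\cite{Leb92}. All these arguments use derivatives of the coefficients, which in a composite are at best of size $1/\ve$.

The study of controllability under homogenization was proposed by Lions~\cite{Lio88}. Avellaneda, Bardos and Rauch~\cite{ABR92} showed that Lipschitz observability is not uniform, already in one dimension, because of wavelengths comparable to $\ve$. Uniform results therefore concern the lower part of the spectrum. Eigenvalues up to $c\ve^{-2}$ were reached by Castro~\cite{Cas99} in one dimension, and by Lebeau~\cite{Leb00} for smooth oscillating densities under the geometric control condition. For $-\dv A(x/\ve)\nabla$ with $A$ Lipschitz, observed on the whole boundary for a large time, Lin and Shen~\cite{LS22} obtained the range $c\ve^{-1/2}$. This was recently extended to $c\ve^{-1}$ by Geng, Wang and Wang~\cite{GWW26} and to $c\ve^{-4/3}$ by Huang and Zhuge~\cite{HZ26}. In each of these results every ray of the limit medium is observed.

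For arbitrary observation sets, uniform estimates are known for \emph{elliptic} equations~\cite{LS19,KZ21,KZZ22,Zha21}. In particular, Armstrong, Kuusi and Smart~\cite{AKS21,AKS23} proved interior three ball inequalities down to the optimal scale for measurable periodic coefficients. To our knowledge, the corresponding problem for waves, that of finding the uniform version of~\eqref{LL}, has remained open. Applying~\eqref{LL} to the homogenized equation does not solve it. Indeed the homogenization error is a power of $\ve$ and gets multiplied by $e^{C\mu}$, so that one can only take $\mu\lesssim|\log\ve|$. We shall reach the optimal range $\mu\lesssim1/\ve$.

\subsection{Main results and comments}

Let $\Omega\subset\R^n$ be a bounded connected open set of class $C^2$ and let $\omega\subset\Omega$ be open and nonempty. We consider a real symmetric matrix $A(x,y)$ and a real function $\rho(x,y)$ on $\R^n\times\R^n$, both measurable and $\mathbb Z^n$-periodic in $y$. We assume that, for some $\Lambda\ge1$,
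\[
\Lambda^{-1}\le A,\rho\le\Lambda,\qquad |A(x,y)-A(x',y)|+|\rho(x,y)-\rho(x',y)|\le\Lambda|x-x'|.
\]
Let $q(x)$ be measurable with $0\le q\le\Lambda$. For $0<\ve\le1$ we put $A^\ve(x)=A(x,x/\ve)$, $\rho^\ve(x)=\rho(x,x/\ve)$ and
\[
H_\ve=-\dv_x(A^\ve\nabla_x)+q,\qquad P_\ve=\rho^\ve\p_t^2+H_\ve.
\]
We study the solutions of
\begin{equation}\label{wave}
P_\ve u=0\ \text{ in }\R\times\Omega,\qquad u|_{\R\times\p\Omega}=0,\qquad(u,\p_tu)|_{t=0}=(u_0,u_1)\in H^1_0\times L^2,
\end{equation}
and we write
\[
\E(u)=\|(u_0,u_1)\|_{H^1_0\times L^2},\quad\N(u)=\|(u_0,\rho^\ve u_1)\|_{L^2\times H^{-1}},\quad\Ob(u)=\|u\|_{L^2((-T,T)\times\omega)}.
\]
With $\T^n=\R^n/\mathbb Z^n$, the homogenized coefficients are $\bar\rho(x)=\int_{\T^n}\rho(x,y)\,dy$ and
\begin{equation}\label{Abar}
\bar A(x)\xi\cdot\xi=\min_{\varphi\in H^1(\T^n)}\int_{\T^n}A(x,y)(\xi+\nabla_y\varphi)\cdot(\xi+\nabla_y\varphi)\,dy.
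\end{equation}
They are Lipschitz, and they define the \emph{homogenized metric} $g=\bar\rho\bar A^{-1}$. Distances for $g$ are measured along paths in $\Omega$, and we set
\[
\Lc=\sup_{x\in\Omega}\dist_g(x,\omega).
\]

\begin{thm}[Uniform stability estimate]\label{thm_main}
Let $T>\Lc$. There is $C>0$ such that for all $\ve\in(0,1]$, all $\mu\ge1$ and all solutions of~\eqref{wave} one has
\begin{equation}\label{main}
\N(u)\le e^{C\mu}\Ob(u)+C\Big(\frac1\mu+\ve\Big)\E(u).
\end{equation}
In particular, for $u\neq0$,
\begin{equation}\label{mainlog}
\N(u)\le C\Big(\frac1{\log(2+\E(u)/\Ob(u))}+\ve\Big)\E(u).
\end{equation}
\end{thm}

\begin{thm}[Exponential instability below the critical time]\label{thm_time}
Let $0<T<\Lc$. There are $C,c>0$ such that for every small $\ve$ some solution of~\eqref{wave} satisfies
\[
\E(u)\le C,\qquad\N(u)\ge c,\qquad\Ob(u)\le Ce^{-c/\ve}.
\]
\end{thm}

None of the three features of Theorem~\ref{thm_main} can be improved in general.
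\begin{itemize}
\item The time is optimal in every medium, by Theorem~\ref{thm_time}.
\item The factor $e^{C\mu}$ is optimal. If $A$ and $\rho$ do not depend on $y$, letting $\ve\to0$ in~\eqref{main} gives back~\eqref{LL}, here for Lipschitz coefficients and a $C^2$ boundary.
\item The additive term $\ve$ is optimal for $n\ge3$. Filonov~\cite{Fil01} constructed a uniformly elliptic H\"older matrix $A$, a number $\lambda>0$ and $0\ne\varphi\in C_0^\infty(\R^n)$ with $-\dv(A\nabla\varphi)=\lambda^2\varphi$. Rescale so that $\supp\varphi$ lies inside a period cell and extend $A$ periodically from this cell. Take $\rho=1$, $q=0$ and $\omega$ not dense. For small $\ve$ and a suitable $k\in\mathbb Z^n$, the solution $u=\cos(\lambda t/\ve)\varphi(x/\ve-k)$ has $\Ob(u)=0$ and $\N(u)\ge c\ve\E(u)$.
\end{itemize}

\begin{remark}
The time $\Lc$ is not the limit of the critical times of the operators $P_\ve$. Take $\Omega$ convex, $A=I$ and $\rho=\rho(y_1)$ smooth and nonconstant. The travel time per unit length along a generic segment tends to $\int_0^1\sqrt\rho$, which is strictly smaller than $\sqrt{\bar\rho}$. Hence there is an interval of times $T$ for which~\eqref{LL} holds for each small $\ve$, but, by Theorem~\ref{thm_time}, only with a constant that blows up as $\ve\to0$.
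\end{remark}

We now state the applications. Denote by $\lambda_i^2$ and $e_i$ the eigenvalues and eigenfunctions of the Dirichlet problem $H_\ve e_i=\lambda_i^2\rho^\ve e_i$, with $\lambda_i>0$ and $(e_i)$ orthonormal in $L^2(\rho^\ve dx)$.

\begin{thm}[Observability, control and decay]\label{thm_app}
Let $T>\Lc$, and let $b\in L^\infty(\Omega)$ satisfy $b\ge0$ and $\inf_\omega b>0$. There is $C>0$ such that the following holds for all $\ve\in(0,1]$.
\begin{enumerate}
\item If $1\le\lambda\le1/(C\ve)$ and $u_0,u_1\in\operatorname{span}\{e_i:\lambda_i\le\lambda\}$, then $\E(u)\le e^{C\lambda}\Ob(u)$.
\item Let $C\ve\le\eta\le1$ and $\|(v_0,v_1)\|_{H^1_0\times L^2}\le1$. There is a control $f$ with $\|f\|_{L^2((-T,T)\times\omega)}\le e^{C/\eta}$ such that the Dirichlet solution of $P_\ve v=1_\omega f$ with data $(v_0,v_1)$ at time $-T$ satisfies
\[
\|(v,\rho^\ve\p_tv)(T)\|_{L^2\times H^{-1}}\le\eta.
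\]
\item Let $v_0,v_1\in H^1_0$ with $H_\ve v_0\in L^2$. The Dirichlet solution of $P_\ve v+b\p_tv=0$ with data $(v_0,v_1)$ at time $0$ satisfies, for $t\ge0$,
\[
\|(v,\p_tv)(t)\|_{H^1_0\times L^2}\le C\Big(\frac1{\log(2+t)}+\ve\Big)\big(\|H_\ve v_0\|_{L^2}+\|v_1\|_{H^1_0}\big).
\]
\end{enumerate}
\end{thm}

The first statement covers eigenvalues up to $c\ve^{-2}$ from any open set, at the exponential cost which is unavoidable in this generality. It does not address the conjecture of~\cite{LS22}, which asks for a bounded cost when the whole boundary is observed. The third statement is a uniform version of Lebeau's logarithmic decay~\cite{Leb96}, effective up to times $e^{c/\ve}$.

\subsection{Idea of the proof and plan of the paper}

A Carleman estimate with weight $e^{\tau\psi}$ is usually obtained from a positive commutator. Here the coefficients cannot be differentiated, so we start from the weights that are compatible with periodicity, namely the linear ones. Conjugating by such a weight shifts the quasimomentum into the complex domain, as in~\cite{Tho73}. When $\ve\tau$ is small only the first Bloch band matters, as in the spectral approach to homogenization~\cite{CV97}. The problem then becomes a division by a holomorphic function with a simple zero, which we perform by Malgrange's method of averaging over circles~\cite{Mal56}. We pass to curved weights by freezing at the scale $\tau^{-1/2}$, following~\cite[Chapter VIII]{Hor63}. Convexity is then produced by a Gaussian average of exponential weights, a device used for the Schr\"odinger equation in~\cite{EKPV08}.

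The resulting estimate holds for every timelike hypersurface of the homogenized metric, provided that time frequencies are at most $M\tau$. It is essential that $M$ can be \emph{any} fixed number. We enforce the restriction by filtering $u$ at a frequency $B\sim M\tau$ with a cut-off of Ehrenpreis type~\cite[Sections 1.3--1.4]{Hor83}, and by treating all time derivatives of the filtered wave at once. Filtering spreads information over a time $h$, up to an error $e^{-cBh}$. In a lens of thickness comparable to $h$ the Carleman weight is at most $e^{C\tau h}$. For a suitable absolute constant $M$ the filtering error therefore beats the weight, however thin the lens is.

Finally, we need no Carleman estimate with boundary terms. We continue the wave up to a distance $1/\tau$ from $\p\Omega$ and use Hardy's inequality in the remaining layer, in the spirit of~\cite{Phu03,Bou10}. To obtain the exact power $1/\mu$ in this way, we have to remove the usual loss of $\tau^{1/2}$ from the Carleman estimate.

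Section~\ref{sec_carl} contains the Carleman estimate. The local propagation result is proved in Section~\ref{sec_local}, and it is globalized in Section~\ref{sec_global}. The three theorems above are deduced in Section~\ref{sec_app}. The cut-offs are constructed in Appendix~\ref{sec_cut}.

\section{The uniform Carleman estimate}\label{sec_carl}

\textbf{Notation:} \textit{Constants $C,c>0$ may depend on $n,\Lambda,A,\rho,\Omega,\omega,T$ and on the auxiliary objects fixed in each statement. They never depend on $\ve$, on the parameters $\tau,B,r,s$ or on the function being estimated.}

\medskip
We write $X=(t,x)$, and $\nabla$, $\dv$ refer to all the variables $X$. Unlabelled norms are $L^2$ norms. For a function $w$ and for $F=(F_0,F')$ with values in $\mathbb C\times\mathbb C^{1+n}$ we set
\[
\nabla_\tau w=(\tau w,\nabla w),\qquad\nabla_\tau^*F=\tau F_0-\dv F'.
\]
Let $a=\operatorname{diag}(-\rho,A)$ and $a^\ve(x)=a(x,x/\ve)$, so that $P_\ve=-\dv(a^\ve\nabla)+q$. The homogenized symbol is
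\[
p(x,\zeta)=\bar A(x)\zeta'\cdot\zeta'-\bar\rho(x)\zeta_0^2,\qquad\zeta=(\zeta_0,\zeta')\in\mathbb C^{1+n},
\]
where the dot product is bilinear. For real $\nu$, the condition $p(x,\nu)>0$ means that $|\nu_0|<|\nu'|_g$.

\subsection{The cell problem}

Fix $x_0\in\R^n$. For $\varphi,v\in H^1(\T^n)$ put
\[
D_\zeta\varphi=(i\zeta_0\varphi,\nabla_y\varphi+i\zeta'\varphi),\qquad\fb_\zeta(\varphi,v)=\int_{\T^n}a(x_0,y)D_\zeta\varphi\cdot D_{-\zeta}v\,dy.
\]
Given $0<\tau\le1$ and $G\in L^2(\T^n)$, we consider the equation
\begin{equation}\label{cell}
\fb_\zeta(\varphi,v)=\int_{\T^n}G\cdot(\tau v,D_{-\zeta}v)\,dy\qquad\text{for all }v\in H^1(\T^n).
\end{equation}

\begin{lem}\label{lem_cell}
There are $c_1,C_1,C>0$ depending on $n,\Lambda$ only, and a holomorphic function $\fp$ on $\{|\zeta|<c_1\}$ with $|\fp(\zeta)-p(x_0,\zeta)|\le C|\zeta|^3$, such that every solution of~\eqref{cell} has the following properties.
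\begin{enumerate}
\item If $|\zeta|<c_1$ and $\fp(\zeta)\ne0$, then
\[
\|(\tau\varphi,D_\zeta\varphi)\|\le C\Big(1+\frac{(\tau+|\zeta|)^2}{|\fp(\zeta)|}\Big)\|G\|.
\]
\item If $\Re\zeta'\in[-\pi,\pi]^n$ and $|\Re\zeta'|\ge C_1(\tau+|\zeta_0|+|\Im\zeta'|)$, then $\|(\tau\varphi,D_\zeta\varphi)\|\le C\|G\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H^1_\perp$ be the space of functions in $H^1(\T^n)$ with mean zero. By Poincar\'e's inequality, $\Re\fb_\zeta(v,\bar v)\ge c\|v\|_{H^1}^2$ on $H^1_\perp$ when $|\zeta|<c_1$. Hence there is a unique $\phi_\zeta\in1+H^1_\perp$ such that $\fb_\zeta(\phi_\zeta,v)=0$ for all $v\in H^1_\perp$, and it depends holomorphically on $\zeta$. Expanding this equation gives $\phi_\zeta=1+i\Xi+O(|\zeta|^2)$ in $H^1$, where $\Xi\in H^1_\perp$ is the corrector, defined by $\dv_yA(x_0,y)(\zeta'+\nabla_y\Xi)=0$. We set $\fp(\zeta)=\fb_\zeta(\phi_\zeta,1)$. Then
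\[
\fp(\zeta)=\int_{\T^n}A(\zeta'+\nabla_y\Xi)\cdot\zeta'\,dy-\bar\rho\zeta_0^2+O(|\zeta|^3)=p(x_0,\zeta)+O(|\zeta|^3).
\]
Write $\varphi=\alpha\phi_\zeta+\varphi_\perp$ with $\alpha\in\mathbb C$ and $\varphi_\perp\in H^1_\perp$. Testing~\eqref{cell} with $\bar\varphi_\perp$ and then with $1$ yields
\[
\|\varphi_\perp\|_{H^1}\le C\|G\|,\qquad|\alpha\,\fp(\zeta)|\le C(\tau+|\zeta|)\|G\|.
\]
The first claim follows, since $\|(\tau\phi_\zeta,D_\zeta\phi_\zeta)\|\le C(\tau+|\zeta|)$.

For the second one, put $m=\|(\nabla_y+i\Re\zeta')\varphi\|$. Fourier series show that $m\ge|\Re\zeta'|\,\|\varphi\|$, so that $(\tau+|\zeta_0|+|\Im\zeta'|)\|\varphi\|\le m/C_1$. For $C_1$ large this gives $\Re\fb_\zeta(\varphi,\bar\varphi)\ge m^2/(2\Lambda)$. The right hand side of~\eqref{cell} with $v=\bar\varphi$ is at most $Cm\|G\|$. Thus $m\le C\|G\|$, which proves the claim.
\end{proof}

\subsection{Linear weights}

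We first treat the exactly periodic operator $P_{\ve,x_0}=-\dv(a(x_0,x/\ve)\nabla)$.

\begin{prop}\label{prop_lin}
For every $N\ge1$ there is $C_N$, depending on $N,n,\Lambda$ only, with the following property. Let $\nu\in\R^{1+n}$ satisfy $|\nu|\le N$ and $p(x_0,\nu)\ge1/N$. Let $0<\tau\le1/(C_N\ve)$, $0<r\le\tau/4$ and $s\in\R$. If $w,\p_tw\in H^1(\R^{1+n})$ and $F\in L^2$ have compact support and $P_{\ve,x_0}w=\nabla_\tau^*F$, then
\begin{equation}\label{lin}
\|e^{\tau\nu\cdot X}\nabla_\tau w\|\le C_N\frac\tau r\|e^{\tau\nu\cdot X+r|\nu\cdot X-s|}F\|+\frac1{N\tau}\|e^{\tau\nu\cdot X}\nabla_\tau\p_tw\|.
\end{equation}
\end{prop}

\begin{proof}
By scaling we may assume that $\ve=1$ and $\tau\le1/C_N$. The Bloch transform
\[
\hat w(\zeta)(y)=\sum_{k\in\mathbb Z^n}\int_\R e^{-i\zeta_0t-i\zeta'\cdot(y+k)}w(t,y+k)\,dt
\]
of a compactly supported $L^2$ function is entire in $\zeta$, with values in $L^2(\T^n)$. If $\mathcal B$ is any translate of $\R\times[-\pi,\pi]^n$ and $\eta\in\R^{1+n}$, Plancherel's theorem gives
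\begin{equation}\label{planch}
\int_{\mathcal B}\|\hat w(\xi+i\eta)\|^2d\xi=(2\pi)^{1+n}\|e^{\eta\cdot X}w\|^2.
\end{equation}
We have $\widehat{\nabla_\tau w}=(\tau\hat w,D_\zeta\hat w)$. Testing the equation with $e^{-i\zeta\cdot X}v(x)$ shows that $\varphi=\hat w(\zeta)$ solves~\eqref{cell} with $G=\hat F(\zeta)$. We take $\zeta=\xi+i\tau\nu$ with $\xi\in\R\times[-\pi,\pi]^n$ and distinguish three regions.

If $|\xi_0|\ge N\tau$, then $\|\widehat{\nabla_\tau w}(\zeta)\|\le(N\tau)^{-1}\|\widehat{\nabla_\tau\p_tw}(\zeta)\|$. This region contributes the last term of~\eqref{lin}.

If $|\xi_0|<N\tau$ and $|\xi'|\ge4C_1N\tau$, the second part of Lemma~\ref{lem_cell} gives $\|\widehat{\nabla_\tau w}(\zeta)\|\le C\|\hat F(\zeta)\|$.

In the remaining region $|\xi|=O_N(\tau)$. The polynomial
\[
Z\mapsto p(x_0,\xi+Z\nu)=p(x_0,\nu)(Z-Z_1)(Z-Z_2)
\]
has real coefficients, so we may assume that $\Im Z_2\le0$. For $|z|\le\tau/2$ we then have $|i\tau+z-Z_2|\ge\tau/2$, and therefore
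\[
\gamma(z):=\frac{\fp(\zeta+z\nu)}{p(x_0,\nu)(i\tau+z-Z_2)}=i\tau+z-Z_1+O_N(\tau^2).
\]
As $\tau$ is small, Cauchy's inequalities give $|\gamma(z)-\gamma(0)|\ge|z|/2$ for $|z|\le\tau/4$. Consequently $|\gamma|\ge r/4$ holds either at $z=0$ or on the whole circle $|z|=r$. At such points $|\fp(\zeta+z\nu)|\ge r\tau/(8N)$, and we apply the first part of Lemma~\ref{lem_cell}. In the second case we also use the mean value property of $z\mapsto e^{izs}\widehat{\nabla_\tau w}(\zeta+z\nu)$. In both cases we obtain
\[
\|\widehat{\nabla_\tau w}(\zeta)\|\le C_N\frac\tau r\Big(\|\hat F(\zeta)\|+\frac1{2\pi r}\int_{|z|=r}|e^{izs}|\,\|\hat F(\zeta+z\nu)\|\,|dz|\Big).
\]
We take the $L^2$ norm in $\xi$ and use~\eqref{planch} for each fixed $z$. The weight which then multiplies $F$ is $e^{\tau\nu\cdot X+\Im z(\nu\cdot X-s)}\le e^{\tau\nu\cdot X+r|\nu\cdot X-s|}$. Adding the three contributions gives~\eqref{lin}.
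\end{proof}

\subsection{Curved weights}

In the rest of this section we fix a compact set $K\subset\R\times\overline\Omega$ and a real function $\psi\in C^2(\R^{1+n})$ such that
\begin{equation}\label{timelike}
p(x,\nabla\psi(t,x))>0\qquad\text{for }(t,x)\in K.
\end{equation}

\begin{prop}\label{prop_curved}
For every $N\ge1$ there is $C_N$ with the following property. Let $1\le\tau\le1/(C_N\ve)$, $0<r\le\tau/4$ and $s\in\R$. If $w,\p_tw\in H^1(\R^{1+n})$ and $F\in L^2$ are supported in $K$ and $P_\ve w=\nabla_\tau^*F$ in $\R^{1+n}$, then
\[
\|e^{\tau\psi}\nabla_\tau w\|\le C_N\frac\tau r\big\|e^{\tau\psi+r|\psi-s|}\big(|F|+\tau^{-1/2}|\nabla_\tau w|\big)\big\|+\frac1{N\tau}\|e^{\tau\psi}\nabla_\tau\p_tw\|.
\]
The same is true for functions with values in $\ell^2$.
\end{prop}

\begin{proof}
Take a smooth partition of unity $(\theta_j)$ subordinate to cubes $Q_j$ of side $2\tau^{-1/2}$ with bounded overlap, such that $|\nabla^k\theta_j|\le C\tau^{k/2}$ for $k\le2$. We keep the cubes that meet $K$ and choose $X_j=(t_j,x_j)\in K\cap Q_j$. Put $a_j^\ve(x)=a(x_j,x/\ve)$. Then $P_{\ve,x_j}(\theta_jw)=\nabla_\tau^*F_j$ with
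\begin{align*}
F_{j,0}&=\theta_jF_0+\tau^{-1}\big(F'\cdot\nabla\theta_j-a^\ve\nabla w\cdot\nabla\theta_j-q\theta_jw\big),\\
F_j'&=\theta_jF'+w\,a^\ve\nabla\theta_j+(a_j^\ve-a^\ve)\nabla(\theta_jw).
\end{align*}
On $Q_j$ we have $|a_j^\ve-a^\ve|\le C\tau^{-1/2}$, and hence
\[
|F_j|\le C\big(|F|+\tau^{-1/2}|\nabla_\tau w|\big),\qquad|\nabla_\tau\p_t(\theta_jw)|\le C\big(|\nabla_\tau\p_tw|+\tau^{1/2}|\nabla_\tau w|\big).
\]
Moreover, $\psi$ differs on $Q_j$ by at most $C/\tau$ from its affine Taylor polynomial at $X_j$. Exchanging the two modifies the weights $e^{\tau\psi}$ and $e^{r|\psi-s|}$ by bounded factors only.

We apply Proposition~\ref{prop_lin} to $\theta_jw$ with $\nu=\nabla\psi(X_j)$, with $s-\psi(X_j)+\nu\cdot X_j$ in place of $s$, and with a large $N'$ in place of $N$. By~\eqref{timelike} the same $N'$ can be used for all $j$. We square and sum over $j$, and over the components in the $\ell^2$-valued case. This gives the stated inequality with last coefficient $C_0/(N'\tau)$, where $C_0$ does not depend on $N'$. It remains to take $N'\ge C_0N$.
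\end{proof}

\subsection{Averaging the weights}

We can now state the estimate that is used in the rest of the paper. Its right hand side carries no additional power of $\tau$.

\begin{thm}\label{thm_carl}
Assume~\eqref{timelike} and let $M\ge1$. There are $C,\kappa_0>0$ such that the following holds for $C\le\tau\le1/(C\ve)$. Let $\chi\in C^2_0(\R\times\Omega;[0,1])$ be supported in $K\cap\{|\psi|\le\kappa_0\}$, with $|\nabla\chi|\le\tau$ and $|\nabla\p_t\chi|\le\tau^2$. Let $\bU,\p_t\bU\in H^1_{\rm loc}(\R\times\Omega;\ell^2)$ satisfy $P_\ve\bU=0$ and
\begin{equation}\label{bern}
|\nabla_\tau\p_t\bU|\le M\tau|\nabla_\tau\bU|\qquad\text{almost everywhere}.
\end{equation}
Then
\begin{equation}\label{carl}
\|e^{\tau\psi}\nabla_\tau(\chi\bU)\|\le C\big\|(e^{\tau\psi/2}+e^{2\tau\psi})\nabla_\tau\bU\big\|_{L^2(\supp\nabla\chi)}.
\end{equation}
\end{thm}

\begin{proof}
Put $W=\chi\bU$ and $G=1_{\supp\nabla\chi}|\nabla_\tau\bU|$. For $\sigma\in[\tau/4,2\tau]$ we have $P_\ve W=\nabla_\sigma^*F$, where
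\[
F=(-\sigma^{-1}a^\ve\nabla\bU\cdot\nabla\chi,\ \bU\,a^\ve\nabla\chi),\qquad|F|\le CG.
\]
By~\eqref{bern} we also have $|\nabla_\tau\p_tW|\le CM\tau(|\nabla_\tau W|+G)$. The quantities $|\nabla_\sigma\cdot|$ and $|\nabla_\tau\cdot|$ are comparable. We apply Proposition~\ref{prop_curved} with parameter $\sigma$ and with $N$ a large multiple of $M$, so that $|\nabla_\tau W|$ can be absorbed from its last term. This yields
\begin{equation}\label{slab}
\|e^{\sigma\psi}\nabla_\tau W\|\le C\frac\tau r\big\|e^{\sigma\psi+r|\psi-s|}\big(G+\tau^{-1/2}|\nabla_\tau W|\big)\big\|
\end{equation}
for all $\sigma\in[\tau/4,2\tau]$, $0<r\le\sigma/4$ and $s\in\R$. The constant does not depend on $\kappa_0$.

Let $\lambda\ge1$ be a constant to be chosen. We set $\kappa_0=1/(4\lambda)$ and $r=\sqrt{\lambda\tau}$, and we assume that $\tau\ge256\lambda$. Then $r\le\tau/16$ and $r\kappa_0\ge1$. Fix $\tau'\in\{3\tau/4,5\tau/4\}$ and put $\Phi=\tau'\psi+r^2\psi^2/2$. For $|s|\le2\kappa_0$ the number $\sigma=\tau'+r^2s$ belongs to $[\tau/4,2\tau]$, and
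\[
\sigma\psi-\tfrac12r^2s^2=\Phi-\tfrac12r^2(\psi-s)^2.
\]
We square~\eqref{slab}, multiply by $re^{-r^2s^2}$ and integrate over $|s|\le2\kappa_0$. Where $|\psi|\le\kappa_0$ one has
\[
\int_{|s|\le2\kappa_0}e^{-r^2(\psi-s)^2}r\,ds\ge1,\qquad\int_\R e^{-r^2(\psi-s)^2+2r|\psi-s|}r\,ds\le C.
\]
Therefore, with $C_2\ge1$ independent of $\lambda$,
\[
\|e^\Phi\nabla_\tau W\|\le C_2\lambda^{-1/2}\big(\tau^{1/2}\|e^\Phi G\|+\|e^\Phi\nabla_\tau W\|\big).
\]
We choose $\lambda=4C_2^2$ and absorb the last term. On $\supp\chi$ we have $r^2\psi^2/2\le\tau|\psi|/8$, so that $\tau'\psi\le\Phi\le\max(\tau\psi/2,2\tau\psi)$. It follows that
\begin{equation}\label{lossy}
\tau^{-1/2}\|e^{\tau'\psi}\nabla_\tau W\|\le\|(e^{\tau\psi/2}+e^{2\tau\psi})G\|,\qquad\tau'\in\{3\tau/4,5\tau/4\}.
\end{equation}
Finally we use~\eqref{slab} once more, now with $\sigma=\tau$, $r=\tau/4$ and $s=0$. The weight on its right hand side is at most $e^{3\tau\psi/4}+e^{5\tau\psi/4}$. Inserting~\eqref{lossy} gives~\eqref{carl}.
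\end{proof}

\section{The local quantitative estimate}\label{sec_local}

From now on $u$ denotes a solution of~\eqref{wave}, and we write $\E,\N,\Ob$ for $\E(u),\N(u),\Ob(u)$. We can expand
\begin{equation}\label{expand}
u=\sum_i(\alpha_i\cos\lambda_it+\alpha_i'\sin\lambda_it)e_i.
\end{equation}
Uniformly in $\ve$, one has $\lambda_i\ge c$ and
\begin{equation}\label{norms}
\N^2\asymp\sum_i(|\alpha_i|^2+|\alpha_i'|^2),\qquad\E^2\asymp\sum_i\lambda_i^2(|\alpha_i|^2+|\alpha_i'|^2).
\end{equation}

Let $0<h\le1$ and $B\ge24/h$. Lemma~\ref{lem_cut} provides an even function $m_{B,h}:\R\to[0,1]$, equal to $1$ on $[-B/2,B/2]$ and supported in $[-B,B]$, whose inverse Fourier transform $k=k_{B,h}$ satisfies
\begin{equation}\label{kernel}
\int_{|t|\le h}|k^{(j)}|\,dt\le2B^{j+1},\qquad\int_{|t|>h}|k^{(j)}|\,dt\le96(2B)^je^{-Bh/24},\qquad j\ge0.
\end{equation}
Let $S_{B,h}$ be the convolution in time with $k$. It multiplies the $i$-th term of~\eqref{expand} by $m_{B,h}(\lambda_i)$, and thus maps solutions to solutions. We introduce the $\ell^2$-valued solution
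\[
\bU_{B,h}=\big((4B)^{-j}\p_t^jS_{B,h}u\big)_{j\ge0}.
\]
By~\eqref{norms} we have, for all $t\in\R$,
\begin{equation}\label{apriori}
\|\bU_{B,h}(t)\|_{L^2(\Omega)}+\|\nabla\bU_{B,h}(t)\|_{L^2(\Omega)}\le C\E,\qquad\|(u-S_{B,h}u)(t)\|_{L^2(\Omega)}\le\frac CB\E.
\end{equation}
The sequence $\p_t\bU_{B,h}$ is $4B$ times the left shift of $\bU_{B,h}$. Hence $\bU_{B,h}$ satisfies the pointwise condition~\eqref{bern} with $M=4B/\tau$.

For a measurable set $V$ we write $\|w\|_{H^1(V)}=\|(w,\nabla w)\|_{L^2(V)}$. As in~\cite{LL19}, the property that we propagate only involves low time frequencies.

\begin{definition}
Let $0<h\le1$. A bounded measurable set $V\subset\R\times\Omega$ is \emph{$h$-observed} if there is $C\ge24/h$ such that
\[
\|S_{B,h}u\|_{H^1(V)}\le e^{CB}\Ob+e^{-B/C}\E
\]
for all $\ve$, all $C\le B\le1/(C\ve)$ and all solutions of~\eqref{wave}. We denote by $\U$ the union of the open sets that are $h$-observed for some $h$.
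\end{definition}

The constant in this definition may always be increased, and factors that are polynomial in $B$ can be absorbed in this way. In particular, a finite union of $h$-observed sets is $h$-observed. The rate $1/C$ may be very small, but the next lemma trades it for an explicit one. We write $K^h=K+[-h,h]\times\{0\}$.

\begin{lem}\label{lem_rate}
Let $K$ be compact, $0<h\le1$ and $K^h\subset\U$. There is $C$ such that for $C\le B\le1/(C\ve)$ one has
\begin{equation}\label{rate}
\|\bU_{B,h}\|_{H^1(K)}\le e^{CB}\Ob+Ce^{-Bh/24}\E.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $K^h$ is contained in a single $h'$-observed set, with constant $C'$. Put $B'=2C'B$. Since $m_{B',h'}=1$ on the support of $m_{B,h}$, we have $\p_t^jS_{B,h}u=k_{B,h}^{(j)}*S_{B',h'}u$. We split the convolution at $|t|=h$ and use~\eqref{kernel} and~\eqref{apriori}. For $B'\le1/(C'\ve)$ this gives
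\[
\|\p_t^jS_{B,h}u\|_{H^1(K)}\le2B^{j+1}\big(e^{C'B'}\Ob+e^{-2B}\E\big)+C(2B)^je^{-Bh/24}\E.
\]
Dividing by $(4B)^j$ and summing over $j$ yields~\eqref{rate}.

In particular $K$ is then $h$-observed. Applying this to small closed balls, we see that each point of $\U$ has a neighborhood which is $h'$-observed for \emph{all} small $h'$. By compactness, every compact subset of $\U$ is therefore contained in a single $h'$-observed set. The general case thus reduces to the first one.
\end{proof}

\begin{lem}\label{lem_start}
One has $(-T,T)\times\omega\subset\U$.
\end{lem}

\begin{proof}
Let $0<h<\min(1,T)$, $I=(-T+h,T-h)$ and $U=S_{B,h}u$. By~\eqref{kernel},
\[
\|\p_t^jU\|_{L^2(I\times\omega)}\le CB^3\big(\Ob+e^{-Bh/24}\E\big),\qquad j=0,1,2.
\]
Let $\omega'\Subset\omega$ be open. Caccioppoli's inequality for $H_\ve U(t)=-\rho^\ve\p_t^2U(t)$ gives the same bound for $\|\nabla_xU\|_{L^2(I\times\omega')}$. Hence $I\times\omega'$ is $h$-observed.
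\end{proof}

We fix a function $\beta\in C^\infty(\R;[0,1])$ with $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,\infty)$.

\begin{prop}[Propagation across timelike hypersurfaces]\label{prop_local}
Let $X_0=(t_0,x_0)\in\R\times\Omega$ and let $f$ be a real $C^2$ function near $X_0$, with $f(X_0)=0$ and $p(x_0,\nabla f(X_0))>0$. If $\{f>0\}\subset\U$ in a neighborhood of $X_0$, then $X_0\in\U$.
\end{prop}

\begin{proof}
After multiplying $f$ by a constant, we may assume that $|\nabla f|\le1$ and $\{f>0\}\subset\U$ in a ball $\{|X-X_0|\le2R\}\subset\R\times\Omega$ with $R\le1$. Let $K=\{|X-X_0|\le R\}$, and let $\psi\in C^2(\R^{1+n})$ be equal to $f-|X-X_0|^2$ near $K$. For $R$ small,~\eqref{timelike} holds. Let $\kappa_0$ be given by Theorem~\ref{thm_carl} with $M=960$. We then fix $0<\kappa<\min(\kappa_0/2,R^2/4)$ and put
\[
h=\kappa/2,\qquad B=240\tau,\qquad\bU=\bU_{B,h},\qquad\chi=1_K\,\beta(f/\kappa)\beta(-\psi/\kappa).
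\]
On $\supp\chi$ we have $-2\kappa\le\psi\le f\le2\kappa$, and hence $|X-X_0|^2\le4\kappa<R^2$. Thus $\chi$ is of class $C^2$, and Theorem~\ref{thm_carl} applies for $C\le\tau\le1/(C\ve)$.

The support of $\nabla\chi$ is covered by
\[
\Sigma_-=\supp\chi\cap\{\psi\le-\kappa\},\qquad\Sigma_+=\supp\chi\cap\{f\ge\kappa\}.
\]
On $\Sigma_-$ the weight on the right of~\eqref{carl} is at most $2e^{-\kappa\tau/2}$, and we use~\eqref{apriori}. On $\Sigma_+$ it is at most $2e^{4\kappa\tau}$. Since $f\ge\kappa/2$ on $\Sigma_+^h$, we have $\Sigma_+^h\subset\U$, and Lemma~\ref{lem_rate} applies with $Bh/24=5\kappa\tau$. Altogether,
\begin{equation}\label{sigmas}
\big\|(e^{\tau\psi/2}+e^{2\tau\psi})\nabla_\tau\bU\big\|_{L^2(\Sigma_-\cup\Sigma_+)}\le C\tau\big(e^{C\tau}\Ob+e^{-\kappa\tau/2}\E\big).
\end{equation}
There is an open neighborhood $V$ of $X_0$ on which $\chi=1$ and $\psi>-\kappa/4$. Keeping only the first component of $\bU$ on the left of~\eqref{carl}, we find
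\[
\|S_{B,h}u\|_{H^1(V)}\le C\tau\big(e^{C\tau}\Ob+e^{-\kappa\tau/4}\E\big).
\]
As $\tau=B/240$, the set $V$ is $h$-observed.
\end{proof}

\begin{remark}
The order of the choices matters. The admissible thickness $\kappa_0$ depends on $M$, while $M$ must be large enough for the filtering error to beat the weight. There is no circularity, because the exponents $4\kappa\tau$ and $Bh/24$ are both linear in $\kappa$.
\end{remark}

\section{Propagation and global estimates}\label{sec_global}

We first show that $\U$ contains the double cone of the homogenized metric. The argument is a variant of the subgradient criterion for Lipschitz functions~\cite{CSW93}, and it needs no regularity of the distance function.

\begin{prop}\label{prop_cone}
One has $\{(t,x)\in\R\times\Omega:|t|+\dist_g(x,\omega)<T\}\subset\U$.
\end{prop}

\begin{proof}
The set $\mathcal Z=(\R\times\Omega)\setminus\U$ is closed in $\R\times\Omega$. Fix $\eta>0$, write $\langle t\rangle=(t^2+\eta^2)^{1/2}$ and define
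\[
\theta(x)=\min\big(T,\ \inf\{\langle t\rangle:(t,x)\in\mathcal Z\}\big).
\]
The function $\theta:\Omega\to[0,T]$ is lower semicontinuous, and the infimum is attained wherever $\theta<T$. By Lemma~\ref{lem_start}, $\theta=T$ on $\omega$.

Let $\gamma>1$, $x_1\in\Omega$ and $\varrho(x)=|x-x_1|_{g(x_1)}$. Choose $R>0$ such that the ellipsoid $E=\{\varrho\le2R\}$ lies in $\Omega$ and $\gamma|d\varrho|_g>1$ on $E\setminus\{x_1\}$. Since $g$ is continuous, $R$ can be chosen uniformly for $x_1$ in a compact subset of $\Omega$. We claim that
\begin{equation}\label{lip}
\theta(x_1)\le\theta(x)+\gamma\varrho(x)\qquad\text{if }\varrho(x)\le R.
\end{equation}
Take a smooth function $\Gamma$ with $\Gamma(r)=\gamma r$ on $[0,R]$, $\Gamma'\ge\gamma$ and $\Gamma(2R)>T$. The function $\theta+\Gamma\circ\varrho$ attains its minimum $m$ over $E$ at some point $x_*$. Since $m\le\theta(x_1)\le T$, this point is interior. Suppose that $x_*\ne x_1$. Then $\theta(x_*)<T$, so $\theta(x_*)=\langle t_*\rangle$ for some $(t_*,x_*)\in\mathcal Z$. The function
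\[
f(t,x)=m-\langle t\rangle-\Gamma(\varrho(x))
\]
is smooth near $(t_*,x_*)$ and vanishes there. It is nonpositive on $\mathcal Z$ near this point, and $|\p_tf|<1<|d_xf|_g$. Proposition~\ref{prop_local} gives $(t_*,x_*)\in\U$, a contradiction. Hence $x_*=x_1$, which proves~\eqref{lip}.

We sum~\eqref{lip} over finer and finer subdivisions of a $C^1$ path from $\omega$ to $x$, and then let $\gamma\to1$. This gives $T\le\theta(x)+\dist_g(x,\omega)$. Thus $\langle t\rangle+\dist_g(x,\omega)\ge T$ on $\mathcal Z$, and we conclude by letting $\eta\to0$.
\end{proof}

So far the constants are uniform only on compact subsets of $\Omega$. One more application of Theorem~\ref{thm_carl}, with a cut-off depending on $\tau$, takes us to the boundary.

\begin{prop}\label{prop_bdry}
Let $T>\Lc$. There are $\delta,C>0$ such that for $C\le\tau\le1/(C\ve)$ one has
\[
\|u\|_{L^2((-\delta,\delta)\times\Omega)}\le e^{C\tau}\Ob+\frac C\tau\E.
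\]
\end{prop}

\begin{proof}
Choose $\delta\in(0,1)$ with $\Lc+3\delta<T$. By Proposition~\ref{prop_cone}, $[-3\delta,3\delta]\times\Omega\subset\U$. Let $d\in C^2(\R^n)$ be positive in $\Omega$, negative outside $\overline\Omega$, and equal near $\p\Omega$ to the signed Euclidean distance. Hardy's inequality implies
\begin{equation}\label{hardy}
\|v\|_{L^2(\{0<d<s\})}\le Cs\|\nabla_xv\|_{L^2(\Omega)},\qquad v\in H^1_0(\Omega),\ s>0.
\end{equation}
We set
\[
\psi(t,x)=d(x)-\eta\big(1-\beta(|t|/\delta)\big),\qquad K=[-2\delta,2\delta]\times\{0\le d\le\eta\}.
\]
For $\eta>0$ small we have $|\nabla_x\psi|=1$ and $|\p_t\psi|\le C\eta/\delta$ on $K$, so we can fix $\eta$ such that~\eqref{timelike} holds. Let $\kappa_0$ be given by Theorem~\ref{thm_carl} with $M=960$, and fix $0<\kappa<\min(\kappa_0/2,\eta/4,\delta)$. As before we take $h=\kappa/2$, $B=240\tau$ and $\bU=\bU_{B,h}$. With $c_\beta=2\sup|\beta'|$, define
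\[
\chi=\beta(d/\kappa)\,\beta(-\psi/\kappa)\,\big(1-\beta(\tau d/c_\beta)\big).
\]
On $\supp\chi$ we have $c_\beta/\tau\le d\le2\kappa$ and $|\psi|\le2\kappa$. Also $d-\psi\le4\kappa<\eta$ there, which forces $|t|<2\delta$. For large $\tau$ we have $|\nabla\chi|\le\tau/2+C\le\tau$ and $|\nabla\p_t\chi|\le C\tau\le\tau^2$. Hence Theorem~\ref{thm_carl} applies.

The support of $\nabla\chi$ is covered by the three subsets $\Sigma_-,\Sigma_+,\Sigma_0$ of $\supp\chi$ on which, respectively,
\[
\psi\le-\kappa,\qquad d\ge\kappa,\qquad d\le2c_\beta/\tau.
\]
The set $\Sigma_+$ lies in the fixed compact set $K_1=[-2\delta,2\delta]\times\{d\ge\kappa\}$, and $K_1^h\subset\U$. Therefore~\eqref{sigmas} holds again, with the same proof. On $\Sigma_0$ we have $\tau\psi\le2c_\beta$, so the weight is bounded. Moreover $\|\nabla_\tau\bU\|_{L^2(\Sigma_0)}\le C\E$ by~\eqref{apriori} and~\eqref{hardy}. We obtain
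\[
\|e^{\tau\psi}\nabla_\tau(\chi\bU)\|\le e^{C\tau}\Ob+C\E.
\]
On $V=(-\delta,\delta)\times\{2c_\beta/\tau\le d\le\kappa\}$ we have $\chi=1$ and $\psi\ge0$, whence
\[
\|S_{B,h}u\|_{L^2(V)}\le e^{C\tau}\Ob+C\tau^{-1}\E.
\]
The same bound holds on $(-\delta,\delta)\times\{0<d<2c_\beta/\tau\}$ by~\eqref{hardy}, and on $K_1$ by Lemma~\ref{lem_rate}. These three sets cover $(-\delta,\delta)\times\Omega$. The second inequality in~\eqref{apriori} allows us to replace $S_{B,h}u$ by $u$.
\end{proof}

\section{Applications}\label{sec_app}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The functions $\cos\lambda_it$ and $\sin\lambda_it$ are orthogonal in $L^2(-\delta,\delta)$, and their norms are bounded below since $\lambda_i\ge c$. By~\eqref{expand} and~\eqref{norms} we get $\N\le C\|u\|_{L^2((-\delta,\delta)\times\Omega)}$.

Let $C_0$ be the constant of Proposition~\ref{prop_bdry} and take $\tau=\min(\mu,1/\ve)/C_0$. If $\tau\ge C_0$, that proposition gives~\eqref{main}. Otherwise $\mu^{-1}+\ve\ge C_0^{-2}$, and~\eqref{main} follows from $\N\le C\E$.

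To obtain~\eqref{mainlog} we may assume that $C\ge1$ in~\eqref{main}. We choose $\mu=(2C)^{-1}\log(2+\E/\Ob)$ if this number is at least $1$, and we use $\N\le C\E$ if it is not. When $\Ob=0$ we let $\mu\to\infty$.
\end{proof}

For Theorem~\ref{thm_time} we show that waves of frequency at most $c/\ve$ travel essentially no faster than the homogenized speed, up to exponentially small errors.

\begin{proof}[Proof of Theorem~\ref{thm_time}]
\emph{The weight.} Choose $x_*\in\Omega$ with $\dist_g(x_*,\omega)>T$. There are $\eta>0$, an open ball $D\Subset\Omega$ centered at $x_*$ and $f\in C^\infty(\R^n)$ such that
\[
|df|_g<1\ \text{ on }\overline\Omega,\qquad f\le0\ \text{ on }D,\qquad f\ge T+\eta\ \text{ on }\omega.
\]
Indeed, let $f_0=\sigma\dist_g(\cdot,x_*)$ with $\sigma<1$ close to $1$. Approximate $f_0$ uniformly by $\sum\theta_if_i$, where $(\theta_i)$ is a fixed finite partition of unity on $\overline\Omega$ and each $f_i$ is a mollification of a small local translate of $f_0$. The differential $\sum\theta_idf_i+\sum(f_i-f_0)d\theta_i$ has norm at most $\sigma+o(1)$, and it remains to subtract a small constant.

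By~\eqref{Abar} and density, for each $x\in\overline\Omega$ there is a smooth periodic function for which the integral in~\eqref{Abar}, with $\xi=\nabla_xf(x)$, is less than $\bar\rho(x)$. This inequality persists near $x$. By a partition of unity in $x$ and convexity, we find $\gamma\in(0,1/2)$ and a smooth $\varphi(x,y)$, periodic in $y$, such that near $\overline\Omega$
\[
\int_{\T^n}A(\nabla_xf+\nabla_y\varphi)\cdot(\nabla_xf+\nabla_y\varphi)\,dy\le(1-2\gamma)\bar\rho.
\]
Put
\[
f_\ve=f+\ve\varphi(x,x/\ve),\qquad V_\ve=(1-\gamma)^{-1}A^\ve\nabla_xf_\ve\cdot\nabla_xf_\ve-\rho^\ve.
\]
For small $\ve$, on each period cell that meets $\Omega$, the function $V_\ve$ is uniformly bounded and has mean at most $-c$. Let $v\in H^1_0(\Omega)$, extended by zero. Applying the $L^1$ Poincar\'e inequality to $|v|^2$ on each cell, and then Young's inequality, we get
\begin{equation}\label{form}
\int_\Omega V_\ve|v|^2dx\le-c\|v\|^2+C\ve^2\|\nabla_xv\|^2.
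\end{equation}

\emph{The energy estimate.} Let $u$ solve~\eqref{wave} with data $(0,u_1)$, where $0\ne u_1\in C_0^\infty(D)$ is real and fixed. The speed of propagation for $P_\ve$ is at most $\Lambda$. Hence there is $h\in(0,1]$, independent of $\ve$, such that $\supp u(t)\subset D$ for $|t|\le h$. With $c_0>0$ to be chosen and $\ve$ small, set
\[
B=\frac{c_0}\ve,\qquad\tau=\frac{Bh}{24(1+\sup_\Omega|f|)},\qquad\bU=\bU_{B,h},
\]
and consider, with summation over the components of $\bU$,
\[
E(t)=\int_\Omega e^{2\tau(f_\ve-t)}\big(\rho^\ve|\p_t\bU|^2+A^\ve\nabla_x\bU\cdot\nabla_x\bU+q|\bU|^2\big)dx.
\]
The equation and the Cauchy--Schwarz inequality give
\begin{align*}
E'(t)&=-2\tau E(t)-4\tau\int_\Omega e^{2\tau(f_\ve-t)}\p_t\bU\,A^\ve\nabla_x\bU\cdot\nabla_xf_\ve\,dx\\
&\le2\tau\int_\Omega e^{2\tau(f_\ve-t)}\big(V_\ve|\p_t\bU|^2-\gamma A^\ve\nabla_x\bU\cdot\nabla_x\bU\big)dx.
\end{align*}
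We apply~\eqref{form} to $v=e^{\tau f_\ve}\p_t\bU$. Since $\tau\le B$ and $|\nabla_x\p_t\bU|\le4B|\nabla_x\bU|$, we have
\[
\ve|\nabla_xv|\le Cc_0\,e^{\tau f_\ve}\big(|\p_t\bU|+|\nabla_x\bU|\big).
\]
Therefore $E'\le0$ if $c_0$ is small enough.

\emph{Conclusion.} By~\eqref{kernel} and the choice of $h$, the $L^2(\Omega\setminus D)$ norms of $\bU(0)$ and $\nabla\bU(0)$ are at most $Ce^{-Bh/24}$. As $f\le0$ on $D$ and $\tau|f_\ve-f|\le C$, the choice of $\tau$ gives $E(0)\le C$. Hence the solution $\tilde u=\p_tS_{B,h}u$, which is even in $t$, satisfies
\[
\|\tilde u(t)\|_{L^2(\omega)}\le Ce^{-\eta\tau}\le Ce^{-c/\ve},\qquad|t|\le T.
\]
Finally $\p_t\tilde u(0)=0$, and $\tilde u(0)$ is obtained by multiplying the coefficients of $u_1$ in the basis $(e_i)$ by $m_{B,h}(\lambda_i)$. Thus $\E(\tilde u)\le C\|u_1\|_{H^1_0}$ and $\|\tilde u(0)-u_1\|\le C/B$. The latter gives $\N(\tilde u)\ge c$ for small $\ve$.
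\end{proof}

The last theorem follows from~\eqref{main} by standard arguments; for the duality see~\cite{Rob95}.

\begin{proof}[Proof of Theorem~\ref{thm_app}]
1. By~\eqref{norms} we have $\E\le C\lambda\N$. We take for $\mu$ a large multiple of $\lambda$. If $\ve\lambda$ is small, the last term of~\eqref{main} is then absorbed by the left hand side.

2. Let $u$ solve~\eqref{wave} and put $W(t)=\int_\Omega\rho^\ve(u\,\p_tv-v\,\p_tu)\,dx$. For any control $f$,
\[
W(T)=W(-T)+\int_{-T}^T\!\int_\omega fu\,dx\,dt.
\]
The linear form $u\mapsto W(-T)$ depends only on $(v_0,v_1)$. By~\eqref{norms}, and by~\eqref{main} with $\mu$ a large multiple of $1/\eta$, it satisfies
\[
|W(-T)|\le C\N\le e^{C/\eta}\Ob+\frac\eta\Lambda\|(u,\p_tu)(T)\|_{H^1_0\times L^2},
\]
provided that $\ve/\eta$ is small. By the Hahn--Banach theorem there are $f$ with $\|f\|\le e^{C/\eta}$ and a linear form $\ell$ on $H^1_0\times L^2$ of norm at most $\eta/\Lambda$ such that, for all $u$,
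\[
W(-T)=-\int_{-T}^T\!\int_\omega fu\,dx\,dt+\ell\big((u,\p_tu)(T)\big).
\]
With this control we have $W(T)=\ell((u,\p_tu)(T))$ for all $u$. This means that $(\rho^\ve v,\rho^\ve\p_tv)(T)$ has norm at most $\eta/\Lambda$ in $L^2\times H^{-1}$, and the claim follows.

3. Normalize so that $\|H_\ve v_0\|_{L^2}+\|v_1\|_{H^1_0}=1$. The energy identities for $v$ and $\p_tv$ show that their energies are nonincreasing, and that
\[
\sup_{s\ge0}\big(\|H_\ve v(s)\|_{L^2}+\|\p_tv(s)\|_{H^1_0}\big)\le C,\qquad\int_0^\infty\!\!\int_\Omega b|\p_tv|^2\le C.
\]
We may assume that $t$ is large. There is $s\in[T,t-T]$ such that $\int_{s-T}^{s+T}\!\int_\Omega b|\p_tv|^2\le C/t$. Let $z$ be the undamped solution with the same Cauchy data as $v$ at time $s$, and let $u=\p_tz(s+\cdot)$. The energy estimate for $P_\ve(z-v)=b\p_tv$ gives $\Ob(u)\le Ct^{-1/2}$. Since $u_0=\p_tv(s)$ and $\rho^\ve u_1=-H_\ve v(s)$, we also have $\E(u)\le C$ and
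\[
\|(v,\p_tv)(t)\|_{H^1_0\times L^2}\le C\|(v,\p_tv)(s)\|_{H^1_0\times L^2}\le C\N(u).
\]
We conclude by applying~\eqref{main} with $\mu=c\log t$ and $c$ small.
\end{proof}

\appendix
\section{A lemma on cut-off functions}\label{sec_cut}

The construction below is the classical one by repeated convolutions, see~\cite[Section 1.3]{Hor83}. We include it because we need bounds for all derivatives of the kernel.

\begin{lem}\label{lem_cut}
Let $0<h\le1$ and $B\ge24/h$. There is an even continuous function $m:\R\to[0,1]$, equal to $1$ on $[-B/2,B/2]$ and supported in $[-B,B]$, such that $k(t)=\frac1{2\pi}\int e^{it\xi}m(\xi)\,d\xi$ satisfies~\eqref{kernel}.
\end{lem}

\begin{proof}
Let $L=\lfloor Bh/12\rfloor$, so that $L\ge2$ and $L\ge Bh/24$. Define $m$ by convolving $1_{[-3B/4,3B/4]}$ with $L$ copies of the uniform probability density on $[-B/(4L),B/(4L)]$. The derivative of this density is a measure of total variation $4L/B$. Hence $|m^{(l)}|\le(4L/B)^l$ for $0\le l\le L$.

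The bound $|k^{(j)}|\le B^{j+1}$ gives the first inequality in~\eqref{kernel}. Integrating by parts $L$ times and using the Leibniz rule, we find
\[
|t|^L|k^{(j)}(t)|\le B\,\|\p_\xi^L(\xi^jm)\|_{L^\infty}\le B^{j+1}\Big(\frac{j+4L}B\Big)^L\le B^{j+1}e^{j/4}\Big(\frac{4L}B\Big)^L\le B(2B)^j\Big(\frac h3\Big)^L.
\]
Since $\int_{|t|>h}|t|^{-L}dt\le4h^{1-L}/L$, it follows that
\[
\int_{|t|>h}|k^{(j)}|\,dt\le\frac{4Bh}L(2B)^j3^{-L}\le96(2B)^je^{-Bh/24}.\qedhere
\]
\end{proof}

\end{document}
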